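\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{definition}{Definition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\St}{\mathbb{S}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\sgn}{sgn}
\newenvironment{pf}{\par\noindent{\sc Proof:}}{\hfill\rule{2mm}{2mm}\par\medskip}

\begin{document}
\title{From Brownian motion with a local time gradient drift\\ to general population diffusions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We construct Brownian motion with a drift that depends on its local time and on the spatial gradient of its local time, with general nonlinear coefficients. For this singular equation we prove existence, uniqueness in law, convergence of the mollified equations, and a Ray--Knight theorem. This gives exploration processes for populations in which the interaction changes the noise as well as the drift. It also constructs the self-repelling Brownian polymer with Dirac interaction from zero local time, and shows that its attractive counterpart collapses in finite time. The main tool is a comparison argument of Yamada--Watanabe type for anticipating solutions of white noise equations.
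\end{abstract}

\section{Introduction}

Stop a reflected Brownian motion $H$ when its local time at the origin reaches $x$. By the second Ray--Knight theorem, its local time profile is then Feller's branching diffusion $dZ_t=2\sqrt{Z_t}\,dW_t$ started from $x$, and $H$ can be read as an exploration of the family trees of this population. Write $L_s(t)$ for the local time at level $t$ up to time $s$. Pardoux and Wakolbinger \cite{PW}, and the same authors with Le \cite{LPW}, showed that competition can be built into the exploration: giving $H$ the drift $\theta/2-\gamma L_s(H_s)$ gives $Z$ the logistic drift $\theta Z-\gamma Z^2$. This was extended to general drifts in \cite{BP}, and to populations with jumps in \cite{BFF,LiPW}. In these works the interaction leaves the noise of the population unchanged. In the continuous case the method forces this, since $H$ is a Girsanov transform of Brownian motion.

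We ask for an exploration process of a general population diffusion
\begin{equation}\label{pop}
dZ_t=b(Z_t)\,dt+\sigma(Z_t)\,dW_t .
\end{equation}
Such equations arise when the turnover of individuals depends on the density, when the environment fluctuates, or when $Z$ is a gene frequency. Our answer is that $H$ should also feel the gradient of its local time:
\begin{equation}\label{formal}
dH_s=dB_s+g\big(H_s,L_s(H_s)\big)\,ds-\frac{\partial}{\partial t}\Big[\Phi\big(t,L_s(t)\big)\Big]_{t=H_s}ds,\qquad H_0=0 .
\end{equation}
The profile $L_s(\cdot)$ is as rough as a Brownian path. The last term is therefore a distribution, evaluated along the very path that creates it.

Equation \eqref{formal} has its own history. For $g=0$ and $\Phi(t,\ell)=\beta\ell$, $\beta>0$, it is the continuum self-repelling polymer of Amit, Parisi and Peliti \cite{APP}. Norris, Rogers and Williams \cite{NRW} treated the case $\Phi=0$, and Durrett and Rogers \cite{DR} introduced models with a smooth interaction kernel. Giles and Gr\"afner \cite{GG} recently constructed the linear singular model. They need a random initial environment that is absolutely continuous with respect to the Gaussian invariant measure, and they point out that the start from a zero environment is not covered. Lupu, Sabot and Tarr\`es \cite{LST1,LST2} used Bass--Burdzy flows to construct two processes which, up to a time change, correspond to $e^{-2\Phi}$ affine in $\ell$. The self-similar motions of \cite{TW,Yu,KMMP} are built from their local time profiles or from lattice walks, and \cite{KMMP} discusses a driving equation heuristically.

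We solve \eqref{formal} for general $\Phi$ and $g$, with no invariant measure and no sign condition. The function $\Phi$ need only be continuous in $t$, so any continuous initial potential is allowed. We also identify the whole field of local times.

Several ingredients are borrowed. Removing a singular drift by a scale function is classical \cite{Br}, and moving scale functions appear in \cite{Da,LST1}. The use of Tanaka's formula follows \cite{NRW,PW}. The white noise attached to $(H_s,L_s(H_s))$ is due to A\"id\'ekon, Hu and Shi \cite{AHS}, and the recovery of a path from the areas under its profiles to T\'oth and Werner \cite{TW}. The new step concerns uniqueness. The profile of any solution satisfies an equation driven by the white noise, but we do not know beforehand that it is adapted in the level variable. It\^o calculus in that variable is thus unavailable. We show that it suffices for the region under the profile to be a local set, in the sense that Schramm and Sheffield \cite{SS} introduced for the free field.

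Section \ref{coupling} defines the field of profiles. The Theorem and three corollaries are stated in Section \ref{main} and proved in Sections \ref{proof} and \ref{cors}. Section \ref{remarks} comments on the method and its limits.

\section{A coupling over the starting points}\label{coupling}

Fix $c\in(0,\infty]$ and let $\St=\R\times[0,c)$. We assume throughout:
\begin{quote}
$\Phi$ and $\partial_\ell\Phi$ are continuous on $\St$. The function $g$ is Borel, locally bounded on $\St$, and continuous outside a closed Lebesgue null set $\mathcal N$.
\end{quote}
Put $w=e^{2\Phi}$, $\dot w=\partial_\ell w$, and
$$\Lambda(t,\ell)=\int_0^\ell w(t,v)\,dv,\qquad G(t,\ell)=2\int_0^\ell (wg)(t,v)\,dv .$$
Let $W$ be a white noise on $\R\times\R_+$. For $p=(a,x)\in\St$ consider, for $t\ge a$,
\begin{align}\label{flow}
\Lambda(t,Z_t)=\Lambda(a,x)&+2\int_a^t\!\!\int_0^{Z_u}w(u,v)\,W(du,dv)\notag\\
&+\int_a^t\big[w(u,Z_u)-\sgn(u)\,w(u,0)+G(u,Z_u)\big]du .
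\end{align}

\begin{lemma}\label{lemflow}
Equation \eqref{flow} has a pathwise unique nonnegative strong solution up to the time at which it reaches $c$. The solution is nondecreasing in $x$.
\end{lemma}
\begin{pf}
This is the usual argument, see \cite[Section 2]{DL}. As a function of $U_t=\Lambda(t,Z_t)$, the drift is locally bounded, locally Lipschitz, and nonnegative at $0$. The infinitesimal variance is continuous and vanishes at $0$. Hence a nonnegative weak solution exists, its martingale part being written as a white noise integral by \cite{EM}. Two solutions with the same noise satisfy locally $d\langle U-U'\rangle\le C|U-U'|\,dt$, so $U-U'$ has no local time at $0$ \cite[Lemma IX.3.3]{RY}. Tanaka's formula and Gronwall's lemma give comparison and pathwise uniqueness. The Yamada--Watanabe theorem gives strong existence.
\end{pf}

For $t\le a$ we use the mirror image of \eqref{flow}, with a backward It\^o integral:
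\begin{align}\label{back}
\Lambda(t,Z_t)=\Lambda(a,x)&-2\int_t^a\!\!\int_0^{Z_u}w(u,v)\,W(du,dv)\notag\\
&+\int_t^a\big[w(u,Z_u)+\sgn(u)\,w(u,0)-G(u,Z_u)\big]du .
\end{align}

\begin{definition}
Let $Z^p=(Z^p_t)_{t\in\R}$ be given by \eqref{flow} and \eqref{back}, each half being frozen if it reaches $c$. We say that $Z^p$ {\em dies out} if it stays below $c$ and has compact support. We put $A^p=\int_\R Z^p_t\,dt$ in that case, and $A^p=\infty$ otherwise. We abbreviate $Z^x=Z^{(0,x)}$.
\end{definition}

The two halves of $Z^p$ use disjoint parts of $W$ and are independent. If $\Phi$ depends on $\ell$ only, put
\begin{equation}\label{sig}
\sigma^2(z)=\frac{4}{w(z)^2}\int_0^z w(v)^2dv,\quad\text{equivalently}\quad (\sigma^2)'+4\Phi'\sigma^2=4,\quad \sigma^2(0)=0 .
\end{equation}
It\^o's formula for $\Lambda^{-1}$ then turns \eqref{flow} into
\begin{equation}\label{hom}
dZ_t=\Big[\frac{(\sigma^2)'(Z_t)}4+\frac{G(t,Z_t)-\sgn(t)\,w(0)}{w(Z_t)}\Big]dt+\frac{2}{w(Z_t)}\int_0^{Z_t}w(v)\,W(dt,dv).
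\end{equation}
The martingale part has quadratic variation $\sigma^2(Z_t)\,dt$.

\section{A Ray--Knight representation}\label{main}

Let $H$ be a continuous real path with a jointly continuous occupation density $L_s(t)$. Put
$$\Gamma_s=\big(H_s,L_s(H_s)\big),\qquad D_s=\{(t,v):\ 0\le v<L_s(t)\}.$$
The occupation times formula, in its time dependent form, gives
\begin{equation}\label{occ}
\int_0^s\eta(\Gamma_r)\,dr=\int_{D_s}\eta(t,v)\,dt\,dv
\end{equation}
for Borel $\eta\ge0$. If the profile were frozen, the last term of \eqref{formal} would be removed by any primitive of $w(\cdot,L_s(\cdot))$. We choose the primitive that treats the two sides of $H_s$ alike:
$$\Sigma_s(y)=\int_0^y w(t,0)\,dt+\frac12\int_\R\sgn(y-t)\big[w(t,L_s(t))-w(t,0)\big]dt .$$
Fix positive numbers $c_n$ increasing strictly to $c$. Let $K_n=(-n,n)\times[0,c_n)$, and let $T_n$ be the first time at which $|H_s|=n$ or $\max_tL_s(t)=c_n$. Note that $T_n\le 2nc_n$.

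\begin{definition}
A {\em solution} of \eqref{formal} consists of a Brownian motion $B$ in some filtration $(\F_s)$ and an adapted continuous process $(H_s)_{s<\zeta}$ with $H_0=0$, having a jointly continuous occupation density $L<c$, such that $T_n<\zeta$ for all $n$, $T_n\uparrow\zeta$, and
\begin{equation}\label{def}
\Sigma_s(H_s)=\int_0^s w(\Gamma_r)\big(dB_r+g(\Gamma_r)\,dr\big),\qquad s<\zeta .
\end{equation}
\end{definition}

For $\Phi=0$ this is the ordinary equation with a local time drift. In general the definition is justified by regularization. Let $\rho$ be a smooth even probability density with compact support, and $\rho_\eps=\eps^{-1}\rho(\cdot/\eps)$. Let $\Phi^\eps,g^\eps$ be smooth functions on $\St$ such that $\Phi^\eps\to\Phi$ and $\partial_\ell\Phi^\eps\to\partial_\ell\Phi$ locally uniformly, while the $g^\eps$ are locally uniformly bounded and converge to $g$ locally uniformly outside $\mathcal N$. Let $H^\eps$ solve \eqref{formal} with $\Phi$, $g$, $L$ replaced by $\Phi^\eps$, $g^\eps$ and
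$$\bar L^\eps_s(t)=\int_0^s\rho_\eps(t-H^\eps_r)\,dr .$$
The drift of this equation is locally Lipschitz in the path. So there is a unique strong solution up to the time $\zeta^\eps$ at which $|H^\eps|$ reaches $\infty$ or $\max\bar L^\eps$ reaches $c$. We write $L^\eps$ for its local time.

For $p=(a,x)\in\St$ define, with $\inf\emptyset=\infty$,
$$\tau^p=\inf\{s<\zeta:\ L_s(a)>x\},\qquad S_x=\tau^{(0,x)} .$$

\medskip\noindent{\bf Theorem}
{\em
\begin{enumerate}
\item[(i)] Equation \eqref{formal} has a solution, and the law of $(H_s)_{s<\zeta}$ is unique.
\item[(ii)] Every solution can be coupled with a white noise $W$, of which $H$ is a measurable function, so that for each $p\in\St$, almost surely,
$$\tau^p=A^p,\qquad\text{and}\qquad L_{\tau^p}(\cdot)=Z^p\quad\text{on }\{\tau^p<\infty\}.$$
\item[(iii)] For every regularization as above, every $s>0$ and every bounded functional $F\ge0$ of the paths up to time $s$ that is continuous for locally uniform convergence,
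$$\liminf_{\eps\to0}\E\big[F(H^\eps,L^\eps);\ \zeta^\eps>s\big]\ge\E\big[F(H,L);\ \zeta>s\big].$$
In particular, if $\zeta=\infty$ a.s., then $\zeta^\eps\to\infty$ in probability and $(H^\eps,L^\eps)$ converges in law to $(H,L)$.
\end{enumerate}}

The first consequence answers the question of the introduction. The normalization $(\sigma^2)'(0)=4$ below only fixes the unit of mass.

\begin{corollary}\label{cor1}
Let $\sigma^2\in C^2[0,c)$ be positive on $(0,c)$, with $\sigma^2(0)=0$ and $(\sigma^2)'(0)=4$. Let $b\in C^1[0,c)$ with $b(0)=0$. Put $h=b-(\sigma^2)'/4$ and take
$$\Phi'=\frac{4-(\sigma^2)'}{4\sigma^2},\qquad g(t,\ell)=\sgn(t)\Big(\frac{h'}2+\Phi'h\Big)(\ell).$$
Then $(Z^x_t)_{t\ge0}$ and $(Z^x_{-t})_{t\ge0}$ are independent solutions of \eqref{pop} started from $x$. The time $S_x$ is finite exactly when both die out, and then $L_{S_x}=Z^x$. In particular, if \eqref{pop} dies out a.s., then $(L_{S_x}(t))_{t\ge0}$ solves \eqref{pop}.
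\end{corollary}

For instance, the Wright--Fisher diffusion with selection has $c=1$, $\sigma^2(z)=4z(1-z)$ and $b(z)=\alpha z(1-z)$. Above the origin its exploration process obeys
$$dH_s=dB_s+\Big[\frac{1-\partial_tL_s}{2(1-L_s)}+\frac\alpha2(1-L_s)\Big](H_s)\,ds .$$
For $\alpha=0$, compare the Brownian burglar and the Jacobi flow \cite{WY,AHS2}.

The second consequence concerns the coupling over ancestral masses. As in \cite{LPW,PW}, order the individuals from left to right. We now let an individual with mass $v$ to its left branch at a rate proportional to $\nu(v)$, with net growth rate $f'(v)$. This corresponds to the field
\begin{equation}\label{turn}
U^y_t=y+\int_0^tf(U^y_u)\,du+2\int_0^t\!\!\int_0^{U^y_u}\sqrt{\nu(v)}\,W^*(du,dv),\qquad t,y\ge0,
\end{equation}
where $W^*$ is a white noise. The populations of \cite{PW,BP} have $\nu\equiv1$.

\begin{corollary}\label{cor2}
Let $f,\nu\in C^1(\R_+)$ with $f(0)=0$ and $\nu>0$, and suppose that each $U^y$ dies out a.s. Let $c=\int_0^\infty dv/\nu(v)$, define $\Lambda$ on $[0,c)$ by $\Lambda'=\nu(\Lambda)$, $\Lambda(0)=0$, and take
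$$w=\nu\circ\Lambda,\qquad g(t,\ell)=\tfrac12\sgn(t)\,(f'-\nu')(\Lambda(\ell)).$$
Let $\hat H$ be $H$ time changed by the inverse of $s\mapsto\int_0^s\one_{\{H_r>0\}}w(L_r(H_r))\,dr$. Let $\hat L$ be its occupation density on $\R_+$, and $\hat S_y$ the inverse of $\hat L_\cdot(0)$. Then $\hat H$ is continuous, and the fields $\{\hat L_{\hat S_y}(t)\}$ and $\{U^y_t\}$ have the same law.
\end{corollary}

The third consequence concerns polymers. Its first part is a continuum version of Davis' dichotomy for reinforced walks \cite{Da}. Its last part is the analogue of T\'oth's theorem for walks with bond repulsion \cite{To}.

\begin{corollary}\label{cor3}
Let $c=\infty$, $g=0$, and let $\Phi$ be a monotone function of $\ell$ only.
\begin{enumerate}
\item[(a)] If $\int_0^\infty e^{2\Phi}=\infty$, then a.s.\ $\zeta=\infty$ and $H$ visits every point at arbitrarily large times. Otherwise, a.s.\ $H$ has bounded range and $L$ is unbounded.
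\item[(b)] If $\Phi(\ell)=\beta\ell$ with $\beta<0$, then $\E\zeta<\infty$. Thus the local time blows up in finite time.
\item[(c)] Let $\Phi(\ell)=\beta\ell$ with $\beta>0$, and let $\mathbf e$ be an independent standard exponential variable. As $s\to\infty$, the law of $s^{-2/3}H_{s\mathbf e}$ converges in total variation to that of $\beta^{1/3}X_{\mathbf e}$, where $X$ is the true self-repelling motion of \cite{TW}.
\end{enumerate}
\end{corollary}

\section{Proof of the Theorem}\label{proof}

The proof rests on two propositions. The first gives existence after a cutoff.

\begin{proposition}\label{exist}
Suppose that $c=\infty$ and that $\Phi,g$ and all $\Phi^\eps,g^\eps$ vanish outside one compact set. Then every sequence $\eps\to0$ has a subsequence along which $(H^\eps,L^\eps)$ converges in law to $(H,L)$, where $H$ is a solution of \eqref{formal} with $\zeta=\infty$.
\end{proposition}

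The second identifies the profiles of an arbitrary solution.

\begin{proposition}\label{RK}
For every solution there is, on an extension of the probability space, a white noise $W$ such that for each $p\in\St$, almost surely,
$$L_s\le Z^p\quad\text{for all }s<\tau^p\wedge\zeta,\qquad\text{and}\qquad L_{\tau^p}=Z^p\quad\text{on }\{\tau^p<\infty\}.$$
\end{proposition}

Both proofs use the following form of Tanaka's formula.

\begin{lemma}\label{tanaka}
Let $H$ be continuous with jointly continuous occupation density $L$, and let $(s,t)\mapsto w_s(t)$ be positive and continuous. Suppose that $Y_s=\int_a^{H_s}w_s(t)\,dt$ is a semimartingale with $d\langle Y\rangle_s=w_s(H_s)^2ds$. Then
$$\int_0^sw_r(a)\,d_rL_r(a)=2Y_s^+-2Y_0^+-2\int_0^s\one_{\{H_r>a\}}dY_r .$$
\end{lemma}
\begin{pf}
The right side is the local time of $Y$ at $0$, that is, the limit as $\delta\to0$ of $\delta^{-1}\int_0^s\one_{\{0\le Y_r<\delta\}}w_r(H_r)^2dr$. Given a small $\alpha>0$, cut $[0,s]$ into intervals $[r_i,r_{i+1}]$ on which $w_r(t)/w_{r_i}(a)\in[1-\alpha,1+\alpha]$ for $t$ near $a$. By the occupation times formula, the $i$th interval contributes in the limit $(1+O(\alpha))\,w_{r_i}(a)\big(L_{r_{i+1}}(a)-L_{r_i}(a)\big)$. Now let $\alpha\to0$.
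\end{pf}

\subsection{Proof of Proposition \ref{exist}}

For fixed $\eps$ the drift of $H^\eps$ is bounded on bounded time intervals. So $\zeta^\eps=\infty$, $L^\eps$ is jointly continuous by Girsanov's theorem, and $\bar L^\eps_s=\rho_\eps*L^\eps_s$. We fix a time horizon $s_*$. Constants may depend on $s_*$ and on the exponent $q\ge2$ below, but not on $\eps$.

Let $w^\eps_s(t)$, $\dot w^\eps_s(t)$ and $g^\eps_s(t)$ be the values of $e^{2\Phi^\eps}$, $\partial_\ell e^{2\Phi^\eps}$ and $g^\eps$ at $(t,\bar L^\eps_s(t))$. These functions and $1/w^\eps_s$ are uniformly bounded, and
\begin{equation}\label{dsw}
\partial_sw^\eps_s(t)=\dot w^\eps_s(t)\,\rho_\eps(t-H^\eps_s).
\end{equation}
Apply It\^o's formula to $Y^{\eps,a}_s=\int_a^{H^\eps_s}w^\eps_s(t)\,dt$. The second order term cancels the gradient drift, which leaves
\begin{align}\label{Yeps}
dY^{\eps,a}_s&=w^\eps_s(H^\eps_s)\big(dB_s+g^\eps_s(H^\eps_s)\,ds\big)+\kappa^\eps_s(a)\,ds,\\
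\kappa^\eps_s(a)&=\int_a^{H^\eps_s}\dot w^\eps_s(t)\,\rho_\eps(t-H^\eps_s)\,dt .\notag
\end{align}
All coefficients here are uniformly bounded.

\medskip\noindent{\em Tightness.} By \eqref{Yeps}, $\|Y^{\eps,a}_s-Y^{\eps,a}_{s'}\|_q\le C|s-s'|^{1/2}$. By \eqref{dsw}, $\int|w^\eps_s-w^\eps_{s'}|\,dt\le C|s-s'|$. Hence
$$|H^\eps_s-H^\eps_{s'}|\le C\big(|Y^{\eps,0}_s-Y^{\eps,0}_{s'}|+|s-s'|\big),$$
and the $H^\eps$ are tight. Next put $\lambda^\eps_s(a)=\int_0^sw^\eps_r(a)\,d_rL^\eps_r(a)$. Lemma \ref{tanaka} gives
$$\|\lambda^\eps_s(a)-\lambda^\eps_{s'}(a)\|_q\le C|s-s'|^{1/2}$$
uniformly in $a$. In particular $L^\eps_{s_*}(a)$ and $\bar L^\eps_{s_*}(a)$ are bounded in $L^q$.

Now subtract the formulas of Lemma \ref{tanaka} at two levels $a<a'\le a+1$. The boundary terms differ by at most $C(a'-a)$. The difference of the $g^\eps$ terms and the bracket of the difference of the martingales are at most $C\int_a^{a'}L^\eps_{s_*}(t)\,dt$. Finally,
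$$\big|\one_{\{H^\eps_r>a\}}\kappa^\eps_r(a)-\one_{\{H^\eps_r>a'\}}\kappa^\eps_r(a')\big|\le C\int_a^{a'}\rho_\eps(t-H^\eps_r)\,dt,$$
and the integral of this in $r$ is at most $C\int_a^{a'}\bar L^\eps_{s_*}(t)\,dt$. The Burkholder--Davis--Gundy inequality yields $\|\lambda^\eps_s(a)-\lambda^\eps_s(a')\|_q\le C|a-a'|^{1/2}$.

By Kolmogorov's criterion, $(B,H^\eps,\lambda^\eps)$ is tight for locally uniform convergence. Passing to a subsequence and using Skorokhod's representation, we assume that it converges a.s.\ to a limit $(B,H,\lambda)$.

\medskip\noindent{\em Convergence of the local times.} Define $L$ by $\Lambda(t,L_s(t))=\lambda_s(t)$. It is continuous and nondecreasing in $s$, and
$$L_s(t)=\int_0^s\frac{d_r\lambda_r(t)}{w(t,L_r(t))},\qquad L^\eps_s(t)=\int_0^s\frac{d_r\lambda^\eps_r(t)}{w^\eps_r(t)} .$$
For $s\le s_*$, all these functions vanish outside one bounded random set of levels. Let $e^\eps_s=\sup_{r\le s,\,t}|L^\eps_r(t)-L_r(t)|$. Since $\rho_\eps*L\to L$ uniformly,
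$$\Big|\frac1{w^\eps_r(t)}-\frac1{w(t,L_r(t))}\Big|\le C_0\,e^\eps_r+o(1)$$
uniformly in $(r,t)$. Moreover $\int_0^sw(t,L_r(t))^{-1}d_r(\lambda^\eps_r-\lambda_r)(t)\to0$ uniformly in $(s,t)$, as one sees by approximating the integrand uniformly by step functions of $r$.

Choose $0=s_0<\dots<s_k=s_*$ with $C_0\sup_t(\lambda_{s_{i+1}}-\lambda_{s_i})(t)\le1/3$. For small $\eps$ we obtain
$$e^\eps_{s_{i+1}}\le e^\eps_{s_i}+\tfrac12e^\eps_{s_{i+1}}+o(1).$$
By induction $e^\eps_{s_*}\to0$. So $L^\eps$ and $\bar L^\eps$ converge uniformly to $L$, and $L$ is the occupation density of $H$.

\medskip\noindent{\em The limit equation.} The increments of $B$ after time $s$ remain independent of $(B,H)$ up to time $s$. So $B$ is a Brownian motion in the filtration of $(B,H)$. By \eqref{occ}, almost every $r$ satisfies $H_r\ne0$ and $\Gamma_r\notin\mathcal N$. For such $r$ we have $g^\eps_r(H^\eps_r)\to g(\Gamma_r)$ and, because $\rho$ is even, $\kappa^\eps_r(0)\to\frac12\sgn(H_r)\dot w(\Gamma_r)$. The integrands $w^\eps_r(H^\eps_r)$ converge uniformly, so the stochastic integrals converge \cite[Theorem 2.2]{KP}. Thus \eqref{Yeps} with $a=0$ becomes
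$$\Sigma_s(H_s)-\Sigma_s(0)=\int_0^sw(\Gamma_r)\big(dB_r+g(\Gamma_r)dr\big)+\frac12\int_0^s\sgn(H_r)\,\dot w(\Gamma_r)\,dr .$$
This is \eqref{def}, since by \eqref{occ}, for every $y$,
\begin{equation}\label{Siga}
\Sigma_s(y)=\Sigma_0(y)-\frac12\int_0^s\sgn(H_r-y)\,\dot w(\Gamma_r)\,dr .
\end{equation}

\subsection{Proof of Proposition \ref{RK}}

Take any solution and let $D_\zeta=\bigcup_{s<\zeta}D_s$. With a white noise $W'$ independent of $\F_\infty$, define for $\eta\in L^2(\R\times\R_+)$
$$W(\eta)=\int_0^\zeta\eta(\Gamma_r)\,dB_r+W'(\eta\one_{D_\zeta^c}),\qquad\mathcal E(\eta)=\exp\big(W(\eta)-\tfrac12\|\eta\|_2^2\big).$$
By \eqref{occ} the bracket of the stochastic integral is at most $\|\eta\|_2^2$. Conditioning first on $\F_\infty$ and then using optional stopping, we get for every stopping time $T\le\zeta$
\begin{equation}\label{cond}
\E[\mathcal E(\eta)\mid\F_T]=\exp\Big(\int_0^T\eta(\Gamma_r)\,dB_r-\frac12\int_{D_T}\eta^2\Big).
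\end{equation}
The case $T=0$ shows that $W$ is a white noise.

Fix $p=(a,x)$. The reflection $(H,B)\mapsto(-H,-B)$ gives a solution with coefficients $\Phi(-t,\ell)$ and $-g(-t,\ell)$, and it exchanges \eqref{flow} and \eqref{back}. It therefore suffices to treat levels $t\ge a$. Fix $n$ with $p\in K:=K_n$, and put
$$T=\tau^p\wedge T_n,\qquad D=D_T,\qquad F_0=\{\tau^p<T_n\}\in\F_T .$$
Always $L_T(a)\le x$. On $F_0$ we have $L_T(a)=x$ and $H_T=a$.

\medskip\noindent{\em An equation for the profile.} By \eqref{def} and \eqref{Siga}, the process $Y^t_s=\Sigma_s(H_s)-\Sigma_s(t)=\int_t^{H_s}w(u,L_s(u))\,du$ satisfies
$$dY^t_s=w(\Gamma_s)\big(dB_s+g(\Gamma_s)ds\big)+\tfrac12\sgn(H_s-t)\,\dot w(\Gamma_s)\,ds .$$
Lemma \ref{tanaka} and \eqref{occ} give
\begin{align*}
\Lambda(t,L_T(t))={}&2\int_t^\infty\big[\one_{\{u<H_T\}}w(u,L_T(u))-\one_{\{u<0\}}w(u,0)\big]du-2\int_0^T\one_{\{H_r>t\}}w(\Gamma_r)\,dB_r\\
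&-\int_t^\infty\big[G(u,L_T(u))+w(u,L_T(u))-w(u,0)\big]du .
\end{align*}
Subtracting the same identity at level $a$, we obtain for $t\ge a$
\begin{align}\label{prof}
\Lambda(t,L_T(t))={}&\Lambda(a,L_T(a))+2\int_0^T\one_{\{a<H_r\le t\}}w(\Gamma_r)\,dB_r\notag\\
&+\int_a^t\big[\sgn(u-H_T)\,w(u,L_T(u))-\sgn(u)\,w(u,0)+G(u,L_T(u))\big]du .
\end{align}

We compare this with a truncated version of \eqref{flow}. For $v>c_n$ replace $w(t,v)$ by $w(t,c_n)$ and $g(t,v)$ by $0$, and let the noise integral run over $v<Z_u\wedge c_n$ only. The proof of Lemma \ref{lemflow} gives a pathwise unique strong solution $(Z_t)_{a\le t\le n}$, which equals $Z^p$ until it reaches $c_n$. Put
$$\tilde D=\{(t,v)\in K:\ t>a,\ v<Z_t\}.$$

\medskip\noindent{\em Local sets.} From now on test functions belong to $L^2(K)$. Call a random set $D\subset K$ {\em local} for a $\sigma$-field $\G$ if $D$ is $\G$-measurable, its boundary is Lebesgue null, and
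$$\E[\mathcal E(\eta)\mid\G]=\exp\Big(W_D(\eta)-\frac12\int_D\eta^2\Big),$$
where $W_D(\eta)$ is linear in $\eta$ and vanishes a.s.\ on $\{\int_D\eta^2=0\}$. Given $\G$, the variable $W(\eta)$ is then Gaussian with mean $W_D(\eta)$ and variance $\int_{K\setminus D}\eta^2$.

By \eqref{cond}, our set $D$ is local for $\F_T$, with $W_D(\eta)=\int_0^T\eta(\Gamma_r)dB_r$. The set $\tilde D$ is also local, $W_{\tilde D}(\eta)$ being the It\^o integral of $\eta\one_{\tilde D}$ in the level variable. To see this, take a further independent white noise $W''$ and form, as It\^o integrals,
$$W^1=\one_{\tilde D}W+\one_{\tilde D^c}W'',\qquad W^2=\one_{\tilde D}W''+\one_{\tilde D^c}W .$$
By L\'evy's characterization these are independent white noises. The process $Z$ also solves the truncated equation driven by $W^1$, so it is a function of $W^1$. Since $W=\one_{\tilde D}W^1+\one_{\tilde D^c}W^2$, the set $\tilde D$ is local for $\sigma(W^1)$.

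The integrals $W_D$ and $W_{\tilde D}$ refer to different filtrations. The next lemma cancels their common part nevertheless.

\begin{lemma}\label{two}
There are linear maps $M,\tilde M:L^2(K)\to L^2(\P)$ such that $W_D-W_{\tilde D}=M-\tilde M$ and
\begin{equation}\label{expo}
\E\exp\Big(M(\eta)-\frac12\int_{D\setminus\tilde D}\eta^2\Big)\le1,\qquad
\E\Big[\exp\Big(\tilde M(\eta)-\frac12\int_{\tilde D\setminus D}\eta^2\Big)\,\Big|\,\F_T\Big]\le1 .
\end{equation}
Moreover $\E M(\eta)=0$ and $\E[\tilde M(\eta)\mid\F_T]=0$.
\end{lemma}
\begin{pf}
Cut $K$ into a $2^m\times2^m$ grid of congruent cells. Let $D^m$ and $\tilde D^m$ be the unions of the cells that meet $D$, respectively $\tilde D$, in positive measure. Up to null sets they decrease to $D$ and $\tilde D$. For a random union of cells $V$, we define $W(\eta\one_V)$ and $\mathcal E(\eta\one_V)$ by substituting the finitely many possible values of $V$. Locality gives
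$$\E\big[(W(\eta\one_{D^m})-W_D(\eta))^2\big]=\E\int_{D^m\setminus D}\eta^2\longrightarrow0,$$
and likewise for $\tilde D$.

Fix $F\in\F_T$. For a deterministic union of cells $V$ put
$$\pi_V=\P(F,\ D^m=V\mid W),\qquad\tilde\pi_V=\P(\tilde D^m=V\mid W)=\one_{\{\tilde D^m=V\}} .$$
By locality, $\E[\pi_V\mathcal E(\eta)]=\E[\pi_V\mathcal E(\eta\one_V)]$ for all $\eta$; by \eqref{cond} this holds even for $\eta\in L^2(\R\times\R_+)$. The variables $\mathcal E(\eta)$ are total in $L^2(\sigma(W))$, so $\pi_V$ is a function of the restriction $W|_V$. The same argument applies to $\tilde\pi_V$, which is a function of $W|_K$. Therefore
\begin{align}\label{sum}
\E\big[\one_F\,\mathcal E(\eta\one_{\tilde D^m\setminus D^m})\big]
&=\sum_{V,V'}\E\big[\pi_V\tilde\pi_{V'}\mathcal E(\eta\one_{V'\setminus V})\big]
=\sum_{V,V'}\E\big[\pi_V\tilde\pi_{V'}\mathcal E(\eta\one_{K\setminus V})\big]\notag\\
&=\sum_V\E\big[\pi_V\,\mathcal E(\eta\one_{K\setminus V})\big]=\P(F).
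\end{align}
In the second step we inserted the factor $\mathcal E(\eta\one_{K\setminus(V\cup V')})$, which has mean one and is independent of the other factors. From now on take $F=\Omega$. Then $\sum_V\pi_V=1$, the two sets can be interchanged, and
\begin{equation}\label{sum2}
\E\,\mathcal E(\eta\one_{D^m\setminus\tilde D^m})=1 .
\end{equation}

Let $O^m=D^m\cup\tilde D^m$. Then $\P(O^m=V\mid W)=\sum_{V'\cup V''=V}\pi_{V'}\tilde\pi_{V''}$ is a function of $W|_V$. For $k<m$, the set $O^k$ contains $O^m$ and is determined by it. Hence
$$\E\big[(W(\eta\one_{O^k})-W(\eta\one_{O^m}))^2\big]=\E\int_{O^k\setminus O^m}\eta^2 .$$
So $W(\eta\one_{O^m})$ has an $L^2$ limit $W_O(\eta)$. Put $M=W_O-W_{\tilde D}$ and $\tilde M=W_O-W_D$. These are the limits of $W(\eta\one_{D^m\setminus\tilde D^m})$ and $W(\eta\one_{\tilde D^m\setminus D^m})$, so \eqref{expo} follows from \eqref{sum}, \eqref{sum2} and Fatou's lemma. For the last assertion, apply Jensen's inequality to \eqref{expo} with $\pm\alpha\eta$, divide by $\alpha$, and let $\alpha\downarrow0$.
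\end{pf}

\noindent{\em The comparison.} For $a\le t\le n$ put
$$\Delta_t=\Lambda(t,L_T(t))-\Lambda(t,Z_t),\qquad M_t=M(\eta_t),\qquad\tilde M_t=\tilde M(\eta_t),$$
where $\eta_t(u,v)=2w(u,v)\one_{\{a<u\le t\}}$. We write $M[I]$ for the increment over an interval $I$, and similarly for other processes. By \eqref{expo}, $M[I]$ and $\tilde M[I]$ are sub-Gaussian with variance parameter at most $C|I|$, so we may take $M$ and $\tilde M$ continuous. Subtracting the equation of $Z$ from \eqref{prof} gives
\begin{equation}\label{Delta}
\Delta[I]=M[I]-\tilde M[I]+\int_I\psi_u\,du,\qquad|\psi_u|\le C,
\end{equation}
where
$$\psi_u=\sgn(u-H_T)\,w(u,L_T(u))-w(u,Z_u)+G(u,L_T(u))-G(u,Z_u).$$
The truncated $w$ and $G$ are Lipschitz in $\ell$, and $w$ is bounded below by a positive constant. Hence
\begin{equation}\label{psi}
\psi_u\le C|\Delta_u|\quad\text{always},\qquad|\psi_u|\le C|\Delta_u|\quad\text{on }F_0,\qquad a<u\le n .
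\end{equation}
The integral of $w^2$ over the part of $D\setminus\tilde D$ above $I$ is at most $C\int_I\Delta^+$. For $\tilde D\setminus D$ it is at most $C\int_I\Delta^-$. So \eqref{expo} and Markov's inequality give, for all deterministic $I$ and all $y,v>0$,
\begin{equation}\label{tail}
\P\Big(|M[I]|\ge y,\ \int_I\Delta^+\le v\Big)+\P\Big(|\tilde M[I]|\ge y,\ \int_I\Delta^-\le v\Big)\le4e^{-y^2/(Cv)} .
\end{equation}
The following statement, proved in the next subsection, replaces the Yamada--Watanabe argument. It involves no filtration.

\begin{proposition}\label{YW}
Let $\Delta,M,\tilde M$ be continuous processes on $[a,t]$ and $\psi$ a measurable process, satisfying \eqref{Delta} and \eqref{tail}. Then almost surely
$$\Delta_t^+\le\Delta_a^++M_t-M_a+\int_a^t\one_{\{\Delta_u\ge0\}}\,\psi_u^+\,du .$$
\end{proposition}

In our case $\Delta_a\le0$ and $\E M_t=0$, and $\E|\Delta_t|$ is bounded by \eqref{Delta}. With \eqref{psi} we get $\E\Delta_t^+\le C\int_a^t\E\Delta_u^+du$. Hence $\Delta\le0$ on $[a,n]$.

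Next apply Proposition \ref{YW} to $-\Delta$, with $M$ and $\tilde M$ interchanged, and multiply by $\one_{F_0}$. On $F_0$ we have $\Delta_a=0$, and $\E[\one_{F_0}\tilde M_t]=0$ because $F_0\in\F_T$. So $\E[\one_{F_0}\Delta_t^-]\le C\int_a^t\E[\one_{F_0}\Delta_u^-]du$, and $\Delta\equiv0$ on $F_0$.

Thus $L_{\tau^p\wedge T_n}\le Z$ on $[a,n]$, with equality on $\{\tau^p<T_n\}$. Since $Z=Z^p$ until $c_n$ is reached, letting $n\to\infty$ proves Proposition \ref{RK}.

\subsection{Proof of Proposition \ref{YW}}

Cut $[a,t]$ into $m$ closed intervals $I_k$ of length $\delta=(t-a)/m$, and put
$$R_k=\Delta^+[I_k]-M[I_k]-\int_{I_k}\one_{\{\Delta_u\ge0\}}\psi_u^+\,du .$$
The sum $\sum_kR_k$ does not depend on $m$, and we must show that it is nonpositive.

Letting $v\to0$ in \eqref{tail} shows that, almost surely, $\tilde M[I_k]=0$ if $\Delta>0$ on $I_k$, and $M[I_k]=0$ if $\Delta<0$ on $I_k$. In both cases $R_k\le0$. There remains the event $E_k$ that $\Delta$ has a zero in $I_k$. Put
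$$N_k=|M[I_k]|+|\tilde M[I_k]|,\qquad\mu_k=\mathrm{Leb}\{u\in I_k:\Delta_u\ne0\},\qquad\xi_k=\delta^{-1}\max_{I_k}|\Delta| .$$
Since $\Delta^+[I_k]\le(\Delta[I_k])^+\le N_k+\int_{I_k}\psi^+$, we have
$$\sum_kR_k\le\sum_k\one_{E_k}\,(2N_k+C\mu_k).$$
The zero set $\mathcal Z$ of $\Delta$ is closed. Hence, by bounded convergence,
\begin{equation}\label{mu}
\E\sum_k\one_{E_k}\mu_k\le\E\,\mathrm{Leb}\{u\in[a,t]:\ 0<\mathrm{dist}(u,\mathcal Z)\le\delta\}\longrightarrow0
\end{equation}
as $m\to\infty$. It remains to show that $\E\sum_k\one_{E_k}N_k\to0$.

We first claim that $\Delta$ is of order $\delta$ on any interval that contains a zero:
\begin{equation}\label{lip}
\P(E_k,\ \xi_k>y)\le Cy^{-2},\qquad y>0,
\end{equation}
uniformly in $m$ and $k$. On $\{\xi_k\le2y\}$, each interval $J\subset I_k$ satisfies $\int_J|\Delta|\le2y\delta|J|$. So \eqref{tail} gives
$$\E\big[\one_{\{\xi_k\le2y\}}M[J]^4\big]\le C(y\delta|J|)^2 .$$
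Apply Kolmogorov's chaining bound \cite[Theorem I.2.1]{RY} to the process $\one_{\{\xi_k\le2y\}}M$, with $I_k$ rescaled to unit length. This gives
$$\E\Big[\one_{\{\xi_k\le2y\}}\sup_{J\subset I_k}M[J]^4\Big]\le Cy^2\delta^4,$$
and the same holds for $\tilde M$. Let $y$ exceed twice the bound on $|\psi|$. On $E_k\cap\{y<\xi_k\le2y\}$, \eqref{Delta} shows that $M$ or $\tilde M$ oscillates on $I_k$ by at least $y\delta/4$. This event thus has probability at most $Cy^{-2}$. Summing over $y,2y,4y,\dots$ proves \eqref{lip} for large $y$, and for small $y$ it is trivial.

Now use $\int_{I_k}|\Delta|\le\delta\,\xi_k\,\mu_k$. For $y,z>0$ and $0<\alpha\le1$, \eqref{tail} and \eqref{lip} give
$$\P(E_k,\ N_k>z\delta)\le Cy^{-2}+\P(E_k,\ \mu_k>\alpha\delta)+4e^{-z^2/(Cy\alpha)} .$$
Let $q_m(z)$ be the average of the left side over $k=1,\dots,m$. The choice $y=z$, $\alpha=1$ gives
$$q_m(z)\le1\wedge\big(Cz^{-2}+4e^{-z/C}\big),$$
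which is integrable in $z$. By \eqref{mu} and Markov's inequality, the average of $\P(E_k,\mu_k>\alpha\delta)$ tends to $0$ for fixed $\alpha$. Letting first $m\to\infty$, then $\alpha\to0$ and then $y\to\infty$, we find $q_m(z)\to0$ for each $z>0$. By dominated convergence,
$$\E\sum_k\one_{E_k}N_k=(t-a)\int_0^\infty q_m(z)\,dz\longrightarrow0 .$$
This proves Proposition \ref{YW}.

\subsection{Completion of the proof of the Theorem}

Take any solution, and $W$ as in Proposition \ref{RK}. If $\tau^p<\infty$, then $Z^p=L_{\tau^p}$ dies out and $A^p=\int L_{\tau^p}(t)\,dt=\tau^p$. Conversely, suppose that $Z^p$ has its support in $(-n,n)$ and its maximum below $c_n$. The profile $L_{T_n}$ either reaches $c_n$ or has $n$ or $-n$ in its support, so it is not dominated by $Z^p$. Hence $\tau^p<T_n$. This proves that $\tau^p=A^p$ a.s.

For $s<s'<\zeta$, the continuous function $L_{s'}-L_s$ has positive integral. So there is a rational point $p=(a,x)$ with $L_s(a)<x<L_{s'}(a)$. Then $\tau^p\in(s,s')$ and $H_{\tau^p}=a$. Thus the finite values of $A^p$, $p$ rational, form a dense subset of $[0,\zeta)$ on which $H$ is known. It follows that $(\zeta,H)$ is a measurable function of $W$, and that this function is the same for every solution. This proves (ii) and uniqueness in law.

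For existence, let $\chi_n$ be smooth, compactly supported in $\St$, and equal to $1$ near the closure of $K_n$. Extend $\chi_n\Phi$ and $\chi_ng$ by zero to $\R\times\R_+$. By Proposition \ref{exist} these coefficients admit a solution $H^n$, and by (ii) we can realize all the $H^n$ as functions of one white noise.

Let $k\le n$, and let $p\in K_k$ be rational. For $H^n$, the event $\{\tau^p<T_k\}$ occurs exactly when the curve from $p$ has its support in $(-k,k)$ and its maximum below $c_k$. By pathwise uniqueness, neither this event nor the curve on it depends on $n\ge k$. By the density argument above, the path $H^n$ stopped at $T_k$ does not depend on $n\ge k$. These paths therefore define a process $H$ on $[0,\zeta)$, where $\zeta=\lim T_k$. By \eqref{def}, each driving Brownian motion is an adapted functional of its path, so the Brownian motions are consistent too. They define a Brownian motion up to time $\zeta$ in the filtration of $H$, which we continue independently after $\zeta$. This proves (i).

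Finally, let $H^{\eps,n}$ be the regularized process with coefficients $\chi_n\Phi^\eps$ and $\chi_ng^\eps$. By Proposition \ref{exist} and uniqueness, it converges in law to $H^n$, jointly with its local time. Since mollifying does not increase the maximum of a profile, $H^{\eps,n}$ agrees with $H^\eps$ up to its own time $T_n$. The condition $T_n>s$ is open in the pair formed by a path and its local time. Hence
$$\liminf_{\eps\to0}\E[F(H^\eps,L^\eps);\ \zeta^\eps>s]\ge\E[F(H,L);\ T_n>s],$$
and letting $n\to\infty$ gives (iii). \hfill\rule{2mm}{2mm}

\section{Proof of the corollaries}\label{cors}

\subsection{Proof of Corollaries \ref{cor1} and \ref{cor2}}

In Corollary \ref{cor1}, $\Phi'$ extends continuously to $0$ because $\sigma^2$ is $C^2$, and the given $\sigma^2$ solves the differential equation in \eqref{sig}. For $t>0$ we have $2wg=(wh)'$, and $h(0)=-1$. So $G=wh+w(0)$, and the drift in \eqref{hom} is $(\sigma^2)'/4+h=b$. The half $t<0$ is symmetric. Part (ii) of the Theorem gives the rest.

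In Corollary \ref{cor2} we have $G=f\circ\Lambda-w+w(0)$ for $t>0$. The formula
$$W^*(\eta)=\iint_{\St}\eta(t,\Lambda(v))\sqrt{w(v)}\,W(dt,dv)$$
defines a white noise, and \eqref{flow} says that $\Lambda(Z^x)$ solves \eqref{turn} with $y=\Lambda(x)$. Both halves of $Z^x$ die out, so $L_{S_x}=Z^x$ a.s. The clock that defines $\hat H$ is flat only on intervals where $H\le0$. On these, $H^+$ and $L_\cdot(t)$, $t\ge0$, are constant. So $\hat H$ is continuous, and by \eqref{occ} its occupation density is the time change of $\Lambda(L)$. Therefore $\hat L_{\hat S_y}=U^y$ a.s., for each $y$.

\subsection{Proof of Corollary \ref{cor3}}

We may assume $w(0)=1$. By \eqref{sig} and \eqref{hom}, each half of $Z^{(a,x)}$, read away from $a$, is a diffusion with variance $\sigma^2$ and drift
$$b_\pm=\frac{(\sigma^2)'}4\pm\frac1w=1-\Phi'\sigma^2\pm\frac1w .$$
The sign is $+$ between $a$ and $0$ (the {\em inner} diffusion) and $-$ elsewhere (the {\em outer} diffusion). Near $0$ we have $\sigma^2(z)=4z+O(z^2)$, $b_+(z)=2+O(z)$ and $b_-(z)=O(z)$. By Feller's test, $0$ is an entrance boundary for the inner diffusion and an exit boundary for the outer one.

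\medskip\noindent(a) Suppose that $\Lambda(\infty)=\infty$. On $[1,\infty)$ the scale density of the outer diffusion is at least a positive multiple of $1/\sigma$. If $\Phi$ is nondecreasing, then $\sigma^2(z)\le4z$. If $\Phi$ is nonincreasing, then $\int_0^zw^2\le\Lambda(z)$, so $1/\sigma\ge(\sqrt\Lambda)'$. In both cases the scale function is unbounded, and the outer diffusion is absorbed at $0$. The inner diffusion does not explode: in the first case $b_+\le2$, and in the second the drift $w+1$ of $\Lambda(Z)$ is at most $2$. So every $\tau^p$ is a.s.\ finite, and $H$ is unbounded above and below.

Moreover $\zeta\ge A^{(n,0)}$, which dominates in law the integral over $[0,n]$ of the inner diffusion started from $0$. By comparison and the Markov property, each unit interval contributes a fixed positive amount with conditional probability bounded below. So this integral tends to infinity, and $\zeta=\infty$.

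Now suppose that $\Lambda(\infty)<\infty$. For the inner diffusion, $\Lambda(Z)$ is bounded and has drift at least $1$. Its mean explosion time is thus at most $\Lambda(\infty)$, from every starting point. By the Markov property and the independence of the two halves,
\begin{equation}\label{surv}
\P(\tau^{(a,x)}<\infty)\le Ce^{-|a|/C}\,\pi(x),
\end{equation}
where $\pi(x)$ is the probability that the outer diffusion from $x$ dies out. If $H$ exceeds $a>0$, then $\tau^{(a',0)}<\infty$ for some rational $a'>a$. At that time the local time at $a$ is $Z^{(a',0)}_a>0$, so $\tau^{(a,0)}<\infty$. By \eqref{surv} and symmetry, the range of $H$ is a.s.\ bounded. Since $T_n<\zeta$ for all $n$, $L$ is unbounded.

\medskip\noindent(b) For $\Phi=\beta\ell$, equations \eqref{flow} and \eqref{back} show that $V=e^{2\beta Z}$ has drift $2\beta(V\pm1)$ and infinitesimal variance $4\beta(V^2-1)$. By It\^o's formula, $\log|V\mp1|$ is a local martingale. For $\beta<0$, optional stopping for the outer diffusion gives $\pi(x)\log2\le\log(1+e^{2\beta x})$, which is integrable in $x$. Since $\zeta$ is the area of $D_\zeta$, \eqref{surv} yields
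$$\E\zeta=\int_\St\P(\tau^p<\infty)\,dp<\infty .$$

\noindent(c) The occupation times formula gives $\int_0^\infty e^{-r/s}\eta(\Gamma_r)\,dr=\int_\St e^{-\tau^p/s}\eta(p)\,dp$. So the pair $\big(s^{-2/3}H_{s\mathbf e},\,s^{-1/3}L_{s\mathbf e}(H_{s\mathbf e})\big)$ has the density
\begin{equation}\label{dens}
(a,x)\longmapsto\E\exp\big(-s^{-1}A^{(s^{2/3}a,\,s^{1/3}x)}\big).
\end{equation}
Let $\xi$ be a Brownian motion with variance $1/\beta$. By the computation in (b), the inner process $\frac1{2\beta}\log(V-1)$ and the outer process $\frac1{2\beta}\log\frac{V+1}2$ are obtained from $\xi$ by inverting the clocks
$$\int_0^\cdot\frac{du}{1+2e^{-2\beta\xi_u}}\qquad\text{and}\qquad\int_0^\cdot\frac{du}{1-e^{-2\beta\xi_u}}$$
respectively, with $\xi$ stopped at $0$ in the second case. In both cases $Z$ differs from the time changed $\xi^+$ by at most $(\log2)/(2\beta)$.

Divide levels by $s^{2/3}$ and heights by $s^{1/3}$. By Brownian scaling this replaces $\beta$ by $\beta s^{1/3}$ in the two exponentials. The first clock then converges to $\int_0^\cdot\one_{\{\xi_u>0\}}du$, and $\xi^+$ vanishes wherever this limit is flat. The second converges to the identity up to the hitting time of $0$. This follows by dominated convergence, since $\int du/\xi_u$ is a.s.\ finite up to that time.

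Hence, for $x>0$, the rescaled curve converges in law, together with the endpoints of its support, to a curve $R$. Here $R$ is a two-sided Brownian motion of variance $1/\beta$ with $R_a=x$, reflected at zero between $a$ and $0$ and absorbed at zero elsewhere. So \eqref{dens} converges to $\E\exp(-\int R_t\,dt)$.

The Ray--Knight theorem of \cite{TW} states that the profile of $X$, at the time when its local time at $a$ exceeds $x$, is such a curve with variance $1$. For $\beta^{1/3}X$ the variance is $1/\beta$. By the argument that gave \eqref{dens}, the limit is therefore the joint density of $\beta^{1/3}X$ and its current local time at time $\mathbf e$. Scheff\'e's lemma completes the proof.

\section{Concluding remarks}\label{remarks}

\subsection{No a priori bound on $S_x$ is needed}
In \cite[Section 5.1]{PW} it is noted that a direct proof of $\E S_x<\infty$ would remove the reflecting barrier from their argument. The proof above needs neither. Before $S_x$, the profile is a subsolution of \eqref{flow} on the right of the origin, and similarly on the left. It therefore lies below $Z^x$, and $S_x\le A^{(0,x)}$ comes out of the comparison.

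\subsection{What is not covered}
We assumed $w(t,0)>0$. If we formally put $w=\ell^\alpha$ and $g=0$ in \eqref{hom}, we obtain the equation for the profiles of the polynomially self-repelling motion of \cite{Yu,KMMP}. Our proof does not cover this degenerate case, nor populations with jumps. Also, part (iii) of the Theorem concerns the limit $\eps\to0$ on bounded time intervals. It makes no claim about the long time behaviour of the polymers of \cite{DR} with a fixed smooth kernel.

\begin{thebibliography}{99}
\bibitem{AHS} E. A\"id\'ekon, Y. Hu, Z. Shi, An infinite-dimensional representation of the Ray--Knight theorems, arXiv:2012.01761.
\bibitem{AHS2} E. A\"id\'ekon, Y. Hu, Z. Shi, The stochastic Jacobi flow, {\em Ann. Probab.} 54 (2026), 1126--1163.
\bibitem{APP} D. Amit, G. Parisi, L. Peliti, Asymptotic behavior of the ``true'' self-avoiding walk, {\em Phys. Rev. B} 27 (1983), 1635--1645.
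\bibitem{BP} M. Ba, E. Pardoux, Branching processes with interaction and a generalized Ray--Knight theorem, {\em Ann. Inst. H. Poincar\'e Probab. Statist.} 51 (2015), 1290--1313.
\bibitem{BFF} J. Berestycki, M. C. Fittipaldi, J. Fontbona, Ray--Knight representation of flows of branching processes with competition by pruning of L\'evy trees, {\em Probab. Theory Related Fields} 172 (2018), 725--788.
\bibitem{Br} T. Brox, A one-dimensional diffusion process in a Wiener medium, {\em Ann. Probab.} 14 (1986), 1206--1218.
\bibitem{Da} B. Davis, Reinforced random walk, {\em Probab. Theory Related Fields} 84 (1990), 203--229.
\bibitem{DL} D. A. Dawson, Z. Li, Stochastic equations, flows and measure-valued processes, {\em Ann. Probab.} 40 (2012), 813--857.
\bibitem{DR} R. Durrett, L. C. G. Rogers, Asymptotic behavior of Brownian polymers, {\em Probab. Theory Related Fields} 92 (1992), 337--349.
\bibitem{EM} N. El Karoui, S. M\'el\'eard, Martingale measures and stochastic calculus, {\em Probab. Theory Related Fields} 84 (1990), 83--101.
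\bibitem{GG} H. Giles, L. Gr\"afner, Construction of the 1d self-repelling Brownian polymer, arXiv:2509.05286.
\bibitem{KMMP} E. Kosygina, L. Mar\^ech\'e, T. Mountford, J. Peterson, Functional limit theorems for self-interacting random walks, arXiv:2610.28935.
\bibitem{KP} T. G. Kurtz, P. Protter, Weak limit theorems for stochastic integrals and stochastic differential equations, {\em Ann. Probab.} 19 (1991), 1035--1070.
\bibitem{LPW} V. Le, E. Pardoux, A. Wakolbinger, ``Trees under attack'': a Ray--Knight representation of Feller's branching diffusion with logistic growth, {\em Probab. Theory Related Fields} 155 (2013), 583--619.
\bibitem{LiPW} Z. Li, E. Pardoux, A. Wakolbinger, The height process of a continuous state branching process with interaction, arXiv:1904.04151.
\bibitem{LST1} T. Lupu, C. Sabot, P. Tarr\`es, Fine mesh limit of the VRJP in dimension one and Bass--Burdzy flow, arXiv:1803.10626.
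\bibitem{LST2} T. Lupu, C. Sabot, P. Tarr\`es, Inverting the Ray--Knight identity on the line, arXiv:1910.06836.
\bibitem{NRW} J. R. Norris, L. C. G. Rogers, D. Williams, Self-avoiding random walk: a Brownian motion model with local time drift, {\em Probab. Theory Related Fields} 74 (1987), 271--287.
\bibitem{PW} E. Pardoux, A. Wakolbinger, From Brownian motion with a local time drift to Feller's branching diffusion with logistic growth, {\em Electron. Commun. Probab.} 16 (2011), 720--731; arXiv:1305.1207.
\bibitem{RY} D. Revuz, M. Yor, {\em Continuous Martingales and Brownian Motion}, 3rd ed., Springer, 1999.
\bibitem{SS} O. Schramm, S. Sheffield, A contour line of the continuum Gaussian free field, {\em Probab. Theory Related Fields} 157 (2013), 47--80.
\bibitem{To} B. T\'oth, The ``true'' self-avoiding walk with bond repulsion on $\mathbb Z$: limit theorems, {\em Ann. Probab.} 23 (1995), 1523--1556.
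\bibitem{TW} B. T\'oth, W. Werner, The true self-repelling motion, {\em Probab. Theory Related Fields} 111 (1998), 375--452.
\bibitem{WY} J. Warren, M. Yor, The Brownian burglar: conditioning Brownian motion by its local time process, {\em S\'eminaire de Probabilit\'es} XXXII (1998), 328--342.
\bibitem{Yu} Y. Yu, The polynomially self-repelling motion, arXiv:2610.38591.
\end{thebibliography}
\end{document}
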